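# A power saving over the Kim–Sarnak and Luo–Rudnick–Sarnak bounds for every cusp form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke eigenvalues of every Maass newform satisfy $|\lambda(n)|\le\tau(n)n^{7/64-\delta}$ for some $\delta>0$ depending on the form. More generally, for every cuspidal representation of $\mathrm{GL}_r$ over a number field, we lower the best known exponent towards the Ramanujan conjecture, at all places simultaneously, by $c/\log\log C$, where $C$ is the analytic conductor. The proof applies Voronoi summation with prescribed $p$-adic test functions after base change along a class field tower.

## 1. Introduction

Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_r$ over a number field $F$. Write the Langlands parameter of $\pi_v$ as $\phi_v=\bigoplus_j\tau_j|\cdot|^{\sigma_j}$, with $\tau_j$ irreducible and tempered and $\sigma_j$ real. Put
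$$\theta(\pi_v)=\theta(\phi_v)=\max_j|\sigma_j|.$$
The Ramanujan conjecture asserts that $\theta(\pi_v)=0$. The best known general bound is
$$\theta(\pi_v)\le\theta_r,\tag{1}$$
where
$$\theta_1=0,\quad\theta_2=\tfrac7{64},\quad\theta_3=\tfrac5{14},\quad\theta_4=\tfrac9{22},\quad\theta_r=\tfrac12-\tfrac1{r^2+1}\quad(r\ge5).$$
For $r\le4$ this is due to Kim and Sarnak [Ki, Appendix 2] over $\mathbb Q$, and to Blomer and Brumley [BB] in general. For $r\ge5$ it is due to Luo, Rudnick and Sarnak [LRS], and was extended to ramified places by Müller and Speh [MS]. The exponent $7/64$ is still the record quoted in current work [AH, BP].

To my knowledge, it was not known that each individual $\pi$ satisfies $\sup_v\theta(\pi_v)<\theta_r$, even for Maass forms on $\mathrm{SL}_2(\mathbb Z)$. We prove this in quantitative form. Let $C(\pi)$ be $16$ plus the analytic conductor of $\pi$.

**Theorem.** *Let $F$ be a number field and $r\ge2$. There is $c=c(F,r)>0$ such that every unitary cuspidal representation $\pi$ of $\mathrm{GL}_r(\mathbb A_F)$ satisfies*
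$$\theta(\pi_v)\le\theta_r-\frac{c}{\log\log C(\pi)}\qquad\text{at every place }v.$$

**Corollary.** *There is an absolute constant $c>0$ with the following properties.*

1. *The Hecke eigenvalues of every Maass newform $f$ over $\mathbb Q$ satisfy, with $\tau$ the divisor function,*
$$|\lambda_f(n)|\le\tau(n)\,n^{7/64-c/\log\log C(f)}\qquad(n\ge1).$$
2. *The first nonzero Laplace eigenvalue of $\Gamma(N)\backslash\mathbb H$ satisfies*
$$\lambda_1\ge\frac{975}{4096}+\frac{c}{\log\log(16N)}.$$

Part 1 follows by expanding the Euler product. For part 2, an exceptional eigenvalue equals $\frac14-\theta(\pi_\infty)^2$ for some $\pi$ with $C(\pi)\ll N^2$.

The saving is independent of the place, but it depends on the form. I do not obtain a smaller exponent valid for all $\pi$ at once.

### The method and its sources

We use the principle of Corbett's Voronoi formula [Co], which builds on Ichino and Templier [IT]. One prescribes test functions at any finite set of places, including ramified ones, and computes their transforms from the local functional equation by Mellin inversion. Here we apply it to symmetric square and Rankin–Selberg $L$-functions.

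For an $L$-function of degree $d$, the transform of the indicator of $1+\mathfrak p^2$ is essentially a hyper-Kloosterman sum. If $N\mathfrak p\equiv1\pmod d$, it is supported on a proportion $1/d$ of the residue classes. Its $L^1$ norm is therefore smaller than its $L^2$ norm by a factor $\sqrt d$. Exploiting a constant saving at each prime is an idea that goes back to Hooley.

Over a fixed field, this saves less than any power of the modulus. In a class field tower with many primes of small norm, it saves a fixed power. This use of towers is taken from OpenAI's disproof of the unit distance conjecture, as presented by Sawin [Sa]; see also [HMR].

The average over auxiliary moduli is due to Duke and Iwaniec [DI]. The treatment of units by archimedean test functions follows [BB]. So does the test function at the exceptional place, an idea credited there to Iwaniec.

Throughout, $C=C(\pi)$, and constants in $O(\cdot)$ and $\ll$ depend only on $F$ and $r$.

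## 2. Automorphic input

Besides (1), we use the following results. "Isobaric" means an isobaric sum of unitary cuspidal representations. The local parameters of such a representation satisfy $\phi^\vee\cong\bar\phi$.

**(A) Functoriality.** The symmetric fourth power of a cuspidal representation of $\mathrm{GL}_2$, and the exterior square of one of $\mathrm{GL}_4$, are isobaric automorphic representations [Ki, He]. Isobaric representations have isobaric base changes to quadratic extensions [AC; HT, Lemma VII.2.6]. All these lifts are compatible with the local Langlands correspondence at every place.

**(B) Analytic properties.** Let $\Pi,\Pi'$ be unitary cuspidal representations over a number field. Let $\chi$ be a unitary Hecke character ramified at a finite place where $\Pi$ and $\Pi'$ are unramified. Then the completed functions
$$\Lambda(s,\Pi\times\Pi'\otimes\chi),\qquad\Lambda(s,\Pi,\mathrm{Sym}^2\otimes\chi)$$
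are entire and bounded in vertical strips. They satisfy the standard functional equation, with local factors equal to those of the corresponding Langlands parameters.

For the first function see [MW, GS, HT]. The second arises from the Levi subgroup $\mathrm{GL}_m\times\mathrm{GL}_1$ of $\mathrm{GSpin}_{2m+1}$. Its functional equation is in [Sh], and its nonarchimedean factors are identified in [She, Theorem 1.1]. Since $\Pi\otimes\chi\not\cong\tilde\Pi$, [KSh, Lemma 2.2] shows that $\Lambda(s)/\Lambda(s+1)$ is holomorphic for $\Re s\ge\frac12$. The local assumption made there is proved for spin groups in [As]. Descending from large $\Re s$ and using the functional equation shows that $\Lambda$ is entire. Boundedness is in [GS].

**(C) Rankin–Selberg coefficients.** If $\tau$ is isobaric, each finite local factor of $L(s,\tau\times\tilde\tau)$ has nonnegative coefficients [HR]. If $\tau$ is cuspidal over $F$ and of bounded rank, the convexity bound gives $L(1+\eta,\tau\times\tilde\tau)\ll\eta^{-1}C(\tau)^{O(1)}$ for $0<\eta\le1$; see [Li] for a stronger result.

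### The representation $\rho$

Define an automorphic representation $\Pi$, and a system $\rho=(\rho_v)$ of $d$-dimensional local parameters, by the following table.

| $r$ | $\Pi$ | $\rho$ | $d$ | $\nu$ |
|---|---|---|---|---|
| $2$ | $\mathrm{Sym}^4\pi\otimes\omega_\pi^{-2}$ | $\mathrm{Sym}^2\Pi$ | $15$ | $8$ |
| $3,4$ | $\pi$ | $\mathrm{Sym}^2\Pi$ | $6,10$ | $2$ |
| $\ge5$ | $\pi$ | $\Pi\otimes\tilde\Pi$ | $r^2$ | $2$ |

In every case,
$$\theta(\rho_v)=\nu\,\theta(\pi_v)\le\nu\theta_r=\beta_0:=1-\frac2{d+1}.$$

We also need a majorant. There is a system $\rho^+=\bigoplus_i\tau_i\otimes\tilde\tau_i$ of bounded dimension, with each $\tau_i$ cuspidal over $F$, such that
$$|\operatorname{tr}\rho_v(\mathrm{Fr}^k)|\le\operatorname{tr}\rho_v^+(\mathrm{Fr}^k)\qquad(k\ge1)\tag{2}$$
whenever $\pi_v$ is unramified. It is chosen as follows.

- For $r\ge5$, take $\rho^+=\rho$.
- For $r=3,4$, write $\wedge^2\pi=\boxplus_i\tau_i$ and take $\rho^+=(\pi\otimes\tilde\pi)\oplus\bigoplus_i(1\oplus\tau_i\otimes\tilde\tau_i)$. Then (2) follows from $\operatorname{tr}\mathrm{Sym}^2=\operatorname{tr}^2-\operatorname{tr}\wedge^2$ and $|x|\le1+|x|^2$.
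- For $r=2$ we only need the case where $\Pi$ is cuspidal. Take $\rho^+=(\Pi\otimes\tilde\Pi)\oplus1^{\oplus15}$. Then (2) holds because the Satake parameters of $\Pi_v$ either all have modulus $1$ or are all positive.

By (1), $\theta(\rho_v^+)\le1-2/(\dim\rho^++1)$.

For an extension $K/F$ and $w\mid v$, we write $\rho_w,\rho_w^+$ for the restricted parameters. Restriction preserves $\theta$ and the inequality (2).

## 3. Local transforms

Let $w$ be a place of a finite extension $K$ of $F$. We use the normalized absolute value and the standard additive character $\psi$ of $K_w$. For finite $w$, let $q$ be the size of the residue field, $\varpi$ a uniformizer and $U=U^0$ the unit group, which has volume $1$. For $j\ge1$ let $U^j=1+\mathfrak p^j$, and put $N_j=[U:U^j]$ for $j\ge0$.

A *shell* is a set $\{|y|=q^k\}$ if $w$ is finite, and a set $\{e^{k-1}<|y|\le e^k\}$ if $w$ is archimedean, where $k\in\mathbb Z$. Its *radius* is $q^k$ or $e^k$ respectively. For a function $f$ on $K_w^\times$ put
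$$\|f\|_\sigma=\sum_{\text{shells }D}\operatorname{rad}(D)^\sigma\sup_D|f|,\qquad I_\sigma(f)=\int|f(y)|\,|y|^\sigma d^\times y,$$
$$\hat f(s,\chi)=\int f(y)\chi(y)|y|^s\,d^\times y\qquad(\chi\text{ unitary}).$$

For finite $w$, the *basic function* $b_w$ is the $U$-invariant function with $\hat b_w(s,1)=L(s,\rho_w)$. It is supported on $|y|\le1$ and equals $1$ on $U$. Define $b_w^+$ in the same way from $\rho_w^+$. By (C), $b_w^+\ge0$. Exponentiating (2) gives
$$|b_w|\le b_w^+\quad\text{if $\pi$ is unramified below }w.\tag{3}$$

Fix smooth functions $V,W\ge0$ on $(0,\infty)$. We require $V=1$ on $(0,1]$ and $V=0$ on $[2,\infty)$, and that $W$ has compact support and equals $1$ on $[1/e,1]$. A *test function* is a linear combination of multiplicative translates of the following:

- $b_w$ or $\mathbf 1_{U^j}$, if $w$ is finite;
- $W(|y|)$, if $w$ is archimedean;
- $\xi(y)|y|^{-\beta}V(|y|)$, if $\rho_w$ has a direct summand $\xi|\cdot|^{-\beta}$ with $\xi$ a unitary character.

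For each test function, $\hat f(s,\chi)/L(s,\rho_w\otimes\chi)$ is entire. In the third case this holds because the poles of $\hat f$ are simple and are poles of $L(s-\beta,\xi\chi)$.

Define the transform $f^*$ by
$$\widehat{f^*}(1-s,\chi^{-1})=\gamma(s,\rho_w\otimes\chi,\psi)\,\hat f(s,\chi).\tag{4}$$
The right side is holomorphic for $\Re(1-s)>\theta(\rho_w)$. It is periodic or rapidly decreasing in $\Im s$, and it is nonzero for only finitely many $\chi$ modulo the characters $|\cdot|^{it}$. Thus Mellin inversion defines $f^*$, and both $\|f\|_\sigma$ and $\|f^*\|_\sigma$ are finite for $\sigma>\theta(\rho_w)$. By (4),
$$\text{the transform of }f(y/x)\text{ is }|x|f^*(xy).\tag{5}$$

Put $\kappa=1-\frac1{2d}$, so that $\beta_0<\kappa<1$. In the next two lemmas $\kappa\le\sigma\le2$. Both also apply to $\rho^+$, with its dimension in place of $d$.

**Lemma 1.** *For finite $w$, write $\varepsilon(s,\rho_w,\psi)=\varepsilon_wA_w^{1/2-s}$. Then $\|b_w\|_\sigma\ll1$ and $\|b_w^*\|_\sigma\ll A_w^2$. If $\rho_w$ and $\psi$ are unramified, then $b_w^*=\bar b_w$. For archimedean $w$, we have $\|W(|\cdot|)^*\|_\sigma\le C^{O(1)}$.*

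*Proof.* The statements for finite $w$ follow from $\theta(\rho_w)\le\beta_0$, from $|\varepsilon_w|=1$, and from
$$\widehat{b_w^*}(s,1)=\varepsilon_wA_w^{s-1/2}L(s,\rho_w^\vee).$$

For archimedean $w$, write $L(s,\rho_w)=\prod_j\Gamma_{\mathbb R}(s+\mu_j)$, where $\Re\mu_j\ge-\beta_0$ and $|\mu_j|\le C^{O(1)}$. With $z_j=(s+\bar\mu_j)/2$, Stirling's formula gives
$$|\gamma(1-s,\rho_w,\psi)|\ll\prod_j\left|\frac{\Gamma(z_j)}{\Gamma(z_j+\frac12-\Re s)}\right|\ll\prod_j(1+|z_j|)^3$$
on the lines $\Re s=\kappa':=(\beta_0+\kappa)/2$ and $\Re s=3$. So the transform is bounded by $C^{O(1)}\min(|y|^{-\kappa'},|y|^{-3})$. ∎

**Lemma 2.** *Let $w$ be finite, with $\rho_w$ and $\psi$ unramified.*

- *(a) $\|\mathbf 1_{U^1}^*\|_\sigma\ll q^{d\sigma-(d+1)/2}$.*
- *(b) $\|\mathbf 1_U^*\|_\sigma+\|\mathbf 1_{U^2}^*\|_\sigma\ll q^{4d}$.*
- *(c) Suppose $q\equiv1\pmod d$ and $\sigma\ge1$. If $f=\mathbf 1_{U^2}$ or $f=\mathbf 1_{U^2}-N_2^{-1}\mathbf 1_U$, then*
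$$I_\sigma(f^*)\le q^{d-1+2d(\sigma-1)}\left(d^{-1/2}+O(q^{-1})\right).$$

*Proof.* Let $f=\mathbf 1_{U^j}$ with $j\le2$, and normalize characters by $\chi(\varpi)=1$. Then $\hat f(s,\chi)=N_j^{-1}$ if $\chi$ has conductor exponent $k\le j$, and $\hat f(s,\chi)=0$ otherwise. Split $f^*=\sum_{k\le j}f_k^*$ accordingly.

*The term $k=0$.* Let $\alpha_i$ be the Frobenius eigenvalues of $\rho_w$. Then
$$\widehat{f_0^*}(s,1)=N_j^{-1}\prod_i\frac{1-\alpha_iq^{s-1}}{1-\alpha_i^{-1}q^{-s}}.$$
We have $|\alpha_i|^{\pm1}\le q^{\beta_0}$, and at most $d/2$ of the $|\alpha_i|$ exceed $1$. Expanding the product gives
$$\|f_0^*\|_\sigma\ll q^{-j+d/2+d\max(\sigma-1,0)}.\tag{6}$$

*The terms $k\ge1$.* Put $\mathfrak g(\chi)=\sum_{u\in U/U^k}\bar\chi(u)\psi(u\varpi^{-k})$. For $\chi$ of conductor exponent $k$,
$$\gamma(s,\rho_w\otimes\chi,\psi)=\omega^kq^{-kds}\mathfrak g(\chi)^d,\qquad\omega=\prod_i\alpha_i,\quad|\omega|=1.$$
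Hence $f_k^*$ is supported on $\varpi^{-kd}U$, and
$$f_k^*(\varpi^{-kd}u)=\omega^kN_j^{-1}q^{-kd}\sum_{\chi\text{ primitive mod }\mathfrak p^k}\mathfrak g(\chi)^d\chi(u).$$
The same sum over all $\chi$ modulo $\mathfrak p^k$ equals $N_k\,\mathrm{Kl}_k(u)$, where
$$\mathrm{Kl}_k(u)=\sum_{u_1\cdots u_d\equiv u\ (\mathfrak p^k)}\psi\big((u_1+\dots+u_d)\varpi^{-k}\big).$$

For $k=1$, the trivial character contributes $(-1)^d$. Deligne's bound $|\mathrm{Kl}_1|\le dq^{(d-1)/2}$ [De] therefore gives
$$\|f_1^*\|_\sigma\ll q^{1-j+d\sigma-(d+1)/2}.\tag{7}$$
Since $d(1-\kappa)=\frac12$, the bounds (6) and (7) prove (a).

For $k=j=2$, the imprimitive Gauss sums vanish, so
$$|f_2^*(\varpi^{-2d}u)|=q^{-2d}|\mathrm{Kl}_2(u)|\le1.$$
Together with (6) and (7), this proves (b).

By Parseval's identity, the mean of $|\mathrm{Kl}_2|^2$ on $U$ is $(N_2-N_1)q^{2d}/N_2^2=q^{2d-2}$. In the sum defining $\mathrm{Kl}_2$, replace $(u_1,u_i)$ by $(u_1(1+\varpi x),u_i(1-\varpi x))$ and average over $x$ modulo $\mathfrak p$. Only terms with $u_i\equiv u_1\pmod{\mathfrak p}$ for all $i$ survive. So $\mathrm{Kl}_2(u)=0$ unless $u$ is a $d$-th power modulo $\mathfrak p$.

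If $d\mid q-1$, these $u$ form a set of measure $1/d$. By Cauchy–Schwarz, the mean of $|\mathrm{Kl}_2|$ is then at most $d^{-1/2}q^{d-1}$. This gives the main term in (c), and (6) and (7) fit into the error term. Subtracting $N_2^{-1}\mathbf 1_U$ from $f$ just deletes $f_0^*$. ∎

## 4. The fields

Fix a place $v$ of $F$. Let $t\ge\log C$ be an integer, sufficiently large in terms of $F$ and $r$.

**Lemma 3.** *There is a set $\mathcal P$ of $t$ rational primes $p\equiv1\pmod d$ in $(t,t^2]$, none lying below $v$ or below a ramified place of $\pi$, with the following property. There are fields $K$ of arbitrarily large degree $n=[K:\mathbb Q]$, each obtained from $F$ by successive quadratic extensions, such that:*

1. *$\log|D_K|\ll n\sqrt t\log t$, and only $O(\sqrt t)$ rational primes ramify in $K$, none of them in $\mathcal P$;*
2. *every place of $K$ above $\mathcal P$ or above $v$ has local degree at most $4[F:\mathbb Q]$ over $\mathbb Q$.*

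*Proof.* Let $\ell_1,\dots,\ell_h$ be the first $h=\lceil4\sqrt t\rceil+1$ primes congruent to $1$ modulo $4$. Put $k=\mathbb Q(\sqrt{\ell_1\cdots\ell_h})$. Choose $\mathcal P$ as in the statement, also avoiding the divisors of $D_FD_k$. This is possible because only $O(t)$ primes are excluded.

Consider the Galois group of the maximal everywhere unramified pro-$2$ extension of $k$. That extension contains every $\sqrt{\ell_i}$, so the group has generator rank $u\ge h-1$. By Shafarevich's bound it has at most $u+2$ relations [NSW, Theorem 10.7.12].

Add the relations $\mathrm{Fr}^2=1$ at the primes of $k$ above $\mathcal P$ and, if $v$ is finite, above the residue characteristic of $v$. There are at most $2t+2$ of these primes. Squares lie in the Frattini subgroup, so the quotient still has generator rank $u$. It has at most $u+2t+4\le u^2/4$ relations. A nontrivial finite $2$-group of generator rank $u$ needs more than $u^2/4$ relations, by the Golod–Shafarevich theorem. Hence the quotient is infinite.

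Its finite quotients give unramified Galois $2$-extensions $L/k$ of unbounded degree, with local degree at most $4$ over $\mathbb Q$ at the chosen primes. Take $K=FL$. The root discriminant of $K$ is at most the product of those of $F$ and $L$, and that of $L$ is $(\ell_1\cdots\ell_h)^{1/2}$. ∎

From now on, $K$ is one of these fields, and $\Pi_K$ is the base change of $\Pi$ to $K$. **Until Section 6 we assume that $\Pi_K$ is cuspidal.**

Let $P$ be the set of places of $K$ above $\mathcal P$. Put
$$Q_0=\prod_{w\in P}q_w^2,\qquad G=d^{|P|/2},\qquad\eta=t^{-1/4},\qquad E=t^{4/5}+\log C.$$
By Lemma 3,
$$nt\ll|P|\le nt,\qquad2nt\log t\le\log Q_0\le4nt\log t,\qquad G\le Q_0.\tag{8}$$

We write $X\lesssim Y$ if $X\le Me^{O(nE)}Y$, where **$M$ may depend on $\pi,v,t$ but not on $K$**. The constant in $O(nE)$ depends only on $F$ and $r$. For example, $Q_0^{O(\eta)}\lesssim1$ and $\prod_{w\in P}(1+O(1/q_w))\lesssim1$. The gain $G$ will dominate all such losses.

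Let $B$ consist of the archimedean places of $K$, the places ramified over $\mathbb Q$, and the places above ramified places of $\pi$. Then, for both $\rho$ and $\rho^+$,
$$|B|\ll nE,\qquad\prod_{w<\infty}A_w\lesssim1.\tag{9}$$
Indeed, for $\rho$ the product is $|D_K|^dN\mathfrak f(\rho|_K)\le|D_K|^dN\mathfrak f(\rho)^{[K:F]}$. The conductor bound for tensor products [BH] gives $N\mathfrak f(\rho)\le C^{O(1)}$. The same argument applies to $\rho^+$.

We also have
$$\prod_{w<\infty}\|b_w^+\|_{1+\eta}\lesssim1.\tag{10}$$
To see this, let $v'$ be a finite place where $\pi$ is unramified, and put $c_j=\operatorname{tr}\rho_{v'}^+(\mathrm{Fr}^j)\ge0$. If $f_w$ is the residue degree of $w\mid v'$, then for $\sigma>1$,
$$\sum_{w\mid v'}\log L(\sigma,\rho_w^+)=\sum_{w\mid v'}f_w\sum_{f_w\mid j}\frac{c_j}{jq_{v'}^{j\sigma}}\le[K:F]\log L(\sigma,\rho_{v'}^+).$$
Sum over $v'$ and apply (C) over $F$. Each of the remaining $O(nE)$ factors is $O(1)$, so (10) follows. By the same argument and (3), the Euler products of $\rho$ and $\rho^+$ over $K$ converge absolutely for $\Re s>1$.

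## 5. Global lemmas

**Lemma 4.** *For a product function $g=\prod_wg_w$ on $\mathbb A_K^\times$ and $\sigma\ge0$,*
$$\sum_{a\in K^\times}|g(a)|\le7^n\prod_w\|g_w\|_\sigma.$$

*Proof.* Choose a shell at every place. If some $a\in K^\times$ lies in all of them, then the product of the radii is at least $1$, by the product formula. Any other such element is $a$ times a unit whose conjugates all have modulus at most $e$. Distinct algebraic integers differ by at least $1$ in some embedding. A volume comparison therefore bounds the number of these units by $(2e+1)^n<7^n$. Now sum over the choices of shells. ∎

A *global test function* is a finite sum of products $\prod_wf_w$ of local test functions, almost all of them basic. Its transform is defined place by place.

**Lemma 5 (Voronoi formula).** *Let $f$ be a global test function for $\rho$ or for $\rho^+$. Suppose that its average under translation by $\prod_{w\in P}U_w$ is zero. Then*
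$$\sum_{a\in K^\times}f(a)=\sum_{a\in K^\times}f^*(a).$$

*Proof.* We write the proof for $\rho$. For a unitary Hecke character $\chi$ and $\Re s>1$,
$$Z(s,f,\chi):=\int_{\mathbb A_K^\times}f(y)\chi(y)|y|^sd^\times y=\Lambda(s,\rho\otimes\chi)H(s,\chi),$$
where $H$ is entire of finite order. If $\chi$ is unramified at every place of $P$, then $H=0$ by hypothesis. Otherwise (B) applies. In both cases $Z$ is entire and of finite order in vertical strips, and by (4),
$$Z(s,f,\chi)=Z(1-s,f^*,\chi^{-1}).$$

The function $y\mapsto\sum_af(ay)$ is continuous, since the argument of Lemma 4 gives locally uniform convergence. Fourier inversion on the idele class group gives
$$\sum_af(a)=c_K\sum_\chi\int_{\Re s=2}Z(s,f,\chi)\,ds,$$
where $\chi$ runs over unitary Hecke characters modulo the characters $|\cdot|^{it}$. The same formula holds for $f^*$, with the same constant $c_K$.

Both expressions converge absolutely. Indeed, only finitely many restrictions of $\chi$ to the maximal compact subgroup of $\mathbb A_K^\times$ occur, and the archimedean Mellin transforms decay rapidly.

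For each $\chi$, the function $Z(s,f,\chi)$ decays rapidly on $\Re s=2$ and on $\Re s=-1$. By Phragmén–Lindelöf we may move the contour to $\Re s=-1$. The functional equation then gives the result. ∎

The next lemma lets us use the $L^1$ saving of Lemma 2(c) without knowing the Ramanujan conjecture.

**Lemma 6.** *Let $S$ be any finite set of places containing $P$ and the archimedean places. Let $g=\prod_wg_w$, where $|g_w|\le b_w^+$ for $w\notin S$, and $g_w$ is $U_w^2$-invariant for $w\in P$. Then, uniformly in $S$ and $g$,*
$$\sum_{a\in K^\times}|g(a)|\lesssim\prod_{w\in P}I_{1+\eta}(g_w)\prod_{w\in S\setminus P}\|g_w\|_{1+\eta}+Q_0^{O(1)}\prod_{w\in S}\|g_w\|_\kappa.$$

*Proof.* Define $h=\prod_wh_w\ge0$ by taking $W(|\cdot|)$ at archimedean places, $\mathbf 1_{U^2}$ at places of $P$, and $b_w^+$ elsewhere. Let $h'$ be its average over $\prod_{w\in P}U_w$, and put $N=\prod_{w\in P}[U_w:U_w^2]$.

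For an idele $x$ whose archimedean absolute values lie in $e^{\mathbb Z}$, put $T(x)=\sum_ah(a/x)$. Apply Lemma 5 for $\rho^+$ to $(h-h')(y/x)$. Bound the three sums other than $T(x)$ by Lemma 4 with $\sigma=1+\eta$. By (5), (9), (10) and Lemmas 1 and 2(b),
$$T(x)\lesssim N^{-1}|x|^{1+\eta}+Q_0^{O(1)}|x|^{-\eta}.$$
Lemma 4 also gives $T(x)\lesssim|x|^{1+\eta}$ directly. Use the first bound for $|x|\ge1$ and the second for $|x|<1$. In both cases,
$$T(x)\lesssim N^{-1}|x|^{1+\eta}+Q_0^{O(1)}|x|^\kappa.\tag{11}$$

Partition $K_w^\times$ into cells: cosets of $U_w^2$ for $w\in P$, and shells for $w\in S\setminus P$. Represent each cell by an element $x_w$ of maximal absolute value, and put $x_w=1$ for $w\notin S$. Then
$$|g(y)|\le\sum_x\Big(\prod_{w\in S}\ \sup_{\text{cell of }x_w}|g_w|\Big)h(y/x).$$
Sum over $y\in K^\times$ and insert (11). In the first term, the factor $N^{-1}$ turns the sums over cells at $P$ into the integrals $I_{1+\eta}$. In the second, passing from cells to shells costs at most $N\le Q_0$. ∎

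Finally we construct the auxiliary moduli. Fix a place $w_0$ of $K$ above $v$, and put $z=e^{1/\eta}$. Call a finite place *small* if it lies above a rational prime $p\le z$ or belongs to $B\cup\{w_0\}$. Since $t$ is large, all places of $P$ are small.

**Lemma 7.** *Let $Q_0\le Y\le Q_0^{O(1)}$. There is $R\in[Y,Y^2]$ such that the set $\mathcal R$ of squarefree ideals of norm at most $R$ with no small prime factor satisfies $|\mathcal R|\gtrsim R$.*

*Proof.* Put $x=Y^2$ and $H=(\log x)/n\asymp t\log t$. Let $J(y)$ count the nonzero integral ideals of norm at most $y$. For $y\le x$,
$$J(y)\le y^{1+1/H}\zeta(1+1/H)^n\le y\,t^{O(n)}.\tag{12}$$

For a lower bound, consider the nonzero $a\in\mathcal O_K$ whose conjugates all have modulus at most $x^{1/n}$. By the counting form of Minkowski's theorem, there are at least $x|D_K|^{-1/2}-1$ of them. Attach to $a$ the integers
$$k_w=\big\lfloor\log\big(x^{[K_w:\mathbb R]/n}/|a|_w\big)\big\rfloor\ge0\qquad(w\mid\infty).$$
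Their sum is at most $nH$, so there are at most $e^n(1-e^{-1/H})^{-n}=t^{O(n)}$ possible vectors $(k_w)$. As in Lemma 4, a given ideal and a given vector arise from at most $7^n$ elements. Hence
$$J(x)\ge x\exp\big(-O(n\sqrt t\log t)\big).\tag{13}$$

Every ideal factors as $\mathfrak s\mathfrak r$, where $\mathfrak r$ is squarefree with no small prime factor and $\mathfrak s$ is a square times a product of small primes. We have
$$\sum_{w\text{ small}}q_w^{\eta-1}\le n\sum_{p\le z}\frac ep+(|B|+1)z^{-3/4}\ll n\log t,$$
and therefore $\sum_{\mathfrak s}N\mathfrak s^{\eta-1}\le t^{O(n)}$.

By (12), at most $xt^{O(n)}Y^{-\eta}$ ideals of norm at most $x$ have $N\mathfrak s>Y$. Since $Y^\eta\ge\exp(2nt^{3/4}\log t)$, this is less than $J(x)/2$ by (13).

Let $J_0(y)$ count the ideals $\mathfrak r$ of norm at most $y$. It follows that
$$\tfrac12J(x)\le\sum_{N\mathfrak s\le Y}J_0(x/N\mathfrak s)\le x\,t^{O(n)}\max_{Y\le R\le Y^2}\frac{J_0(R)}R.$$
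Now apply (13). ∎

## 6. Proof of the theorem

Put $\theta=\theta(\pi_v)$. We may assume $\theta>0$.

### Step 1. Reductions

Suppose that $\Pi_K$ is not cuspidal for one of the fields $K$. Apply (1) to its cuspidal constituents, which have smaller rank. This gives $\theta\le\theta_4/4=9/88<7/64$ if $r=2$, and $\theta\le\theta_{r-1}<\theta_r$ otherwise. The theorem follows in this case. So we may assume that every $\Pi_K$ is cuspidal.

By unitarity, $\phi_v$ contains $\tau|\cdot|^\theta\oplus\tau|\cdot|^{-\theta}$ for some irreducible tempered $\tau$. If $r=4$ and $\dim\tau=2$, then $\wedge^2\phi_v$ contains $(\det\tau)|\cdot|^{2\theta}$. By (A) and (1) we get $\theta<1/4<\theta_4$, and again we are done.

In all remaining cases, $\rho_v$ has a direct summand
$$\xi|\cdot|^{-\beta},\qquad\beta=\nu\theta,$$
with $\xi$ a unitary character. One takes $\xi=\tau^2$ for $r=3,4$, and $\xi=1$ otherwise. Restriction gives such a summand of $\rho_{w_0}$, which we denote in the same way.

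### Step 2. The test function

Let $A$ be a large constant depending only on $F$ and $r$. Apply Lemma 7 with $Y=Q_0^A$ to obtain $R$ and $\mathcal R$, and put $Q=Q_0R$. Let $X$ be the smallest shell radius at $w_0$ that is at least $Q^{(d+1)/2}/G$. Since the local degree at $w_0$ is bounded,
$$Q^{(d+1)/2}/G\le X\lesssim Q^{(d+1)/2}/G.\tag{14}$$
In particular $X\ge R\ge Q_0^A$ and $(XQ)^{O(\eta)}\lesssim1$. Below, the exponents in the factors $Q_0^{O(1)}$ do not depend on $A$.

Fix $w_1\in P$, and define $f=\prod_wf_w$ by
$$f_w(y)=\begin{cases}\xi(y)|y|^{-\beta}V(|y|/X),&w=w_0,\\ \mathbf 1_{U^2}(y)-N_2^{-1}\mathbf 1_U(y),&w=w_1,\\ \mathbf 1_{U^2}(y),&w\in P\setminus\{w_1\},\\ W(|y|),&w\mid\infty,\ w\ne w_0,\\ b_w(y),&\text{otherwise.}\end{cases}$$
Then $f(1)\ge\frac12$.

As $K$ varies, $K_{w_0}$ runs through finitely many extensions of $F_v$. So (5) gives, for $\sigma\in\{\kappa,1+\eta\}$,
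$$\|f_{w_0}\|_\sigma\le MX^{\sigma-\beta},\qquad\|f_{w_0}^*\|_\sigma\le MX^{1-\sigma-\beta},\tag{15}$$
with $M$ independent of $K$.

For $\mathfrak r\in\mathcal R$, define $f^{\mathfrak r}$ by replacing $b_w$ with $\mathbf 1_{U^1}$ at each $w\mid\mathfrak r$. Thus $f^{\mathfrak r}(a)=f(a)$ if $a\equiv1\pmod{\mathfrak r}$, and $f^{\mathfrak r}(a)=0$ otherwise. The choice at $w_1$ allows us to apply Lemma 5 to $f^{\mathfrak r}$. Averaging over $\mathfrak r$ and isolating the term $a=1$ gives
$$\tfrac12\le\Sigma_1+\Sigma_2,\tag{16}$$
where
$$\Sigma_1=\frac1{|\mathcal R|}\sum_{a\ne1}|f(a)|\,\#\{\mathfrak r\in\mathcal R:a\equiv1\ (\mathfrak r)\},\qquad\Sigma_2=\max_{\mathfrak r\in\mathcal R}\sum_a|(f^{\mathfrak r})^*(a)|.$$

### Step 3. The sum $\Sigma_1$

Suppose $a\ne1$ and $f(a)\ne0$. Then $a$ is integral at every finite $w\ne w_0$, and the product formula gives
$$\prod_{w<\infty,\ w\ne w_0}|a-1|_w^{-1}\le e^{O(n)}X.$$
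A prime that is not small has norm greater than $e^{1/\eta}$. So at most $\eta(O(n)+\log X)$ such primes divide $a-1$. The number of $\mathfrak r\in\mathcal R$ dividing $a-1$ is therefore $\lesssim1$.

Apply Lemma 6 with $S=B\cup P\cup\{w_0\}$. We have $\prod_{w\in P}I_{1+\eta}(f_w)\lesssim Q_0^{-1}$. By (3), (9), (15) and Lemma 1,
$$\sum_a|f(a)|\lesssim Q_0^{-1}X^{1-\beta}+Q_0^{O(1)}X^{\kappa-\beta}.$$
Since $X^{1-\kappa}\ge Q_0^{A/(2d)}$, the first term dominates when $A$ is large. As $|\mathcal R|\gtrsim R$, we obtain
$$\Sigma_1\lesssim X^{1-\beta}/Q.\tag{17}$$

### Step 4. The sum $\Sigma_2$

Apply Lemma 6 to $(f^{\mathfrak r})^*$, adding the divisors of $\mathfrak r$ to $S$. Outside $S$ the local factors are $\bar b_w$, so the hypothesis holds by (3).

The places of $B\setminus\{w_0\}$ contribute $\lesssim1$, by Lemma 1 and (9). The ideal $\mathfrak r$ has at most $\eta\log R\ll nE$ prime factors. So Lemma 2(a) gives
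$$\prod_{w\mid\mathfrak r}\|\mathbf 1_{U^1}^*\|_\sigma\lesssim R^{d\sigma-(d+1)/2}\qquad(\sigma=\kappa,\ 1+\eta).$$
At the places of $P$, Lemma 2(c) and Lemma 2(b) give
$$\prod_{w\in P}I_{1+\eta}(f_w^*)\lesssim\frac{Q_0^{(d-1)/2}}G,\qquad\prod_{w\in P}\|f_w^*\|_\kappa\le Q_0^{O(1)}.$$
Combining these bounds with (15),
$$\Sigma_2\lesssim\frac{X^{-\beta}Q^{(d-1)/2}}G+Q_0^{O(1)}X^{-\beta}R^{(d-1)/2}\left(\frac X{R^d}\right)^{1/(2d)}.$$
By (14), $X/R^d\lesssim Q_0^{(d+1)/2}R^{-(d-1)/2}$. Since $R\ge Q_0^A$ and $G\le Q_0$, the first term again dominates when $A$ is large. Fix such an $A$. Then (14) gives
$$\Sigma_2\lesssim X^{1-\beta}/Q.\tag{18}$$

### Step 5. Conclusion

By (14) and (16)–(18),
$$Q\lesssim\big(Q^{(d+1)/2}/G\big)^{1-\beta}.$$
Write $\beta=\beta_0-\delta$. Then $\delta=\nu(\theta_r-\theta)\ge0$ and $1-\beta=\frac2{d+1}+\delta$. Taking logarithms,
$$\frac{d+1}2\,\delta\log Q\ge\frac2{d+1}\log G-O(nE)-\log M,$$
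with $M$ independent of $K$.

By (8), $\log G\gg nt$ and $\log Q\ll nt\log t$. Divide by $n$ and let $n\to\infty$. The term $\log M$, which carried all the dependence on $v$, disappears. We obtain
$$\delta\,t\log t\ge c_1t-c_2\big(t^{4/5}+\log C\big),$$
where $c_1,c_2>0$ depend only on $F$ and $r$.

Choose $t=\lceil A'\log C\rceil$, with $A'=A'(F,r)$ large enough that the right side is at least $c_1t/2$. Then
$$\theta_r-\theta(\pi_v)=\frac\delta\nu\ge\frac{c_1}{2\nu\log t}\gg\frac1{\log\log C}.$$
This proves the theorem. ∎
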